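# The random Ramsey theorem for hypergraphs, up to finitely many densities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nenadov, Person, Škorić and Steger proved that $n^{-1/m_\ell(F)}$ is the threshold for the random $\ell$-uniform hypergraph to be Ramsey for $F$ when $F$ is a clique. We prove this for every $\ell$-graph $F$ whose density $m_\ell(F)$ lies outside a finite set depending only on $\ell$. For $\ell=3$ the exceptional set is exactly $\{1/3,1/2,1\}$. With at least $\ell$ colours it is exactly $\{1/\ell,\dots,1/2,1\}$. The main tool is a submodular inequality satisfied by all minimal Ramsey hypergraphs.

## 1. Introduction

We identify an $\ell$-graph with its edge set. Write $G\to(F)_r$ if every $r$-colouring of the edges of $G$ contains a monochromatic copy of $F$. Put
$$m(G)=\max_{\emptyset\ne X\subseteq G}\frac{e(X)}{v(X)},\qquad m_\ell(F)=\max_{X\subseteq F,\ e(X)\ge2}\frac{e(X)-1}{v(X)-\ell}.$$
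We call $F$ *strictly $\ell$-balanced* if only $X=F$ attains the second maximum. We say that $(F,r)$ *has the expected threshold* if there are $c,C>0$ such that
$$\lim_{n\to\infty}\Pr\big[G^{(\ell)}(n,p)\to(F)_r\big]=\begin{cases}0&\text{if }p\le cn^{-1/m_\ell(F)},\\ 1&\text{if }p\ge Cn^{-1/m_\ell(F)}.\end{cases}$$

### Previous results

Rödl and Ruciński [12] proved that every graph containing a cycle has the expected threshold. For hypergraphs, the 1-statement holds for all $r\ge2$ and all $F$ of maximum degree at least 2, by Friedgut, Rödl and Schacht [6] and Conlon and Gowers [4]. The following is known about the 0-statement.

- Nenadov, Person, Škorić and Steger [10] reduced it to a deterministic colouring problem and solved that problem for cliques.
- Thomas [13] treated further special classes. I know this thesis only through its descriptions in [2, 7, 10], so individual cases below may overlap with it.
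- Bowtell, Hancock and Hyde [2] proved it for strictly $\ell$-balanced $F$ with $m_\ell(F)>1$ that have weak chromatic number at least $\ell+1$ or satisfy $m(F)>\binom{v(F)}{\ell-2}+1$. This covers a $1-o(1)$ proportion of all $\ell$-graphs, but leaves infinitely many densities open.
- Gugelmann et al. [7] showed that other kinds of threshold occur for $\ell\ge4$.

The general problem is described as open in [9]. Conlon [3, Problem 2.3] asks for the threshold of every 3-graph.

### New results

**Theorem 1.** *Let $\ell\ge3$ and $r\ge2$, and let $F$ be a strictly $\ell$-balanced $\ell$-graph with at least three edges. Suppose that one of the following holds:*

- *(a) $\ell=3$;*
- *(b) $r\ge\ell$;*
- *(c) $m_\ell(F)>1$, and either $v(F)\ge2\ell$ or $e(F)>1+2\ell\log_2(3\ell)$;*
- *(d) $v(F)>(2\ell^2)^{\ell^{2\ell}}$.*

*Then every $G$ with $G\to(F)_r$ has $m(G)>m_\ell(F)$, and $(F,r)$ has the expected threshold.*

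Every $F$ with at least two edges contains a strictly $\ell$-balanced $F'$ with $m_\ell(F')=m_\ell(F)$, and the 0-statement for $F'$ implies that for $F$. If $F'$ has only two edges, then $m_\ell(F)\in\{1,1/2,\dots,1/\ell\}$. So Theorem 1 gives a statement with no balancedness assumption.

**Corollary 2.** *For each $\ell\ge3$ there is a finite set $E_\ell\subset(0,\,2\ell\log_2(3\ell)]$ such that $(F,r)$ has the expected threshold for every $r\ge2$ and every $\ell$-graph $F$ with at least two edges and $m_\ell(F)\notin E_\ell$. One can take $E_3=\{1/3,1/2,1\}$. If $r\ge\ell$, it suffices that $m_\ell(F)\notin\{1,1/2,\dots,1/\ell\}$.*

**Sharpness.** If $G\to(F)_r$ and $m(G)\le m_\ell(F)$, then $G$ appears with probability bounded away from zero at $p=cn^{-1/m_\ell(F)}$, so the 0-statement fails. Taking $F$ and $G$ to be sunflowers with $2$ and $r+1$ edges shows that each of $1,1/2,\dots,1/\ell$ must be excluded.

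Next let $F$ consist of $q+1$ edges on $\ell+1$ vertices, where $q\ge2$ and $rq\le\ell$. (For $q=2$ this $F$ is used in [7].) Then $m_\ell(F)=q$, while $K^{(\ell)}_{\ell+1}\to(F)_r$ and $m(K^{(\ell)}_{\ell+1})=1$. Hence (a) extends to no $\ell\ge4$, the bound in (b) is optimal up to a factor 2, and the edge bound in (c) is optimal up to a factor $O(\log\ell)$.

Conlon's problem is thus settled for all 3-graphs with $m_3(F)>1$ and all linear 3-graphs containing a cycle. We do not treat the 3-graphs in which every densest strictly balanced subgraph has two edges.

**Methods.** Growth sequences come from [10, 12]. Matroid partition and the "petal" property of Section 5 were used for random graphs by Kuperwasser, Samotij and Wigderson [8]. The main new ingredient is Lemma 5.

## 2. Reduction to obstructions

From now on $F$ is strictly $\ell$-balanced. Set
$$t=e(F)-1\ge2,\qquad \alpha=\frac1{m_\ell(F)}=\frac{v(F)-\ell}{t},\qquad \rho(X)=v(X)-\alpha e(X).$$
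Strict balancedness says that, for nonempty $X\subseteq F$,
$$\rho(X)\ge\ell-\alpha,\quad\text{with equality exactly when $X=F$ or $e(X)=1$.}\tag{1}$$
Applying (1) to a pair of edges, and to $F$ minus an edge, gives two facts.

- **(F1)** Two edges of $F$ share fewer than $\ell-\alpha$ vertices.
- **(F2)** Each edge of $F$ has fewer than $\alpha$ vertices of degree one.

In particular, $F$ has two intersecting edges, so the 1-statement applies and $\alpha<\ell-1$.

A *step* replaces a hypergraph $Z$ by $Z\cup A$, where $A$ is a copy of $F$ with an edge in $Z$ and an edge outside $Z$. Its *overlap* $J$ has vertex set $V(A)\cap V(Z)$ and edge set $A\cap Z$. Overlaps may have isolated vertices, and these count towards $v(J)$. The *cost* of the step is
$$\rho(Z)-\rho(Z\cup A)=\rho(J)-(\ell-\alpha).$$
By (1), the cost is a nonnegative multiple of $1/t$. It is zero exactly when $J$ is a single edge with no further vertices, and then we call the step *regular*.

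Let $G$ be minimal with $G\to(F)_r$. Then $G$ can be reached by steps from any nonempty $Z\subseteq G$, since otherwise it would split into two parts that can be coloured separately. Hence $\rho(Z)\ge\rho(G)$. Call $G$ an *obstruction* if $\rho(G)\ge0$. This is equivalent to $m(G)\le m_\ell(F)$.

The next lemma is essentially the reduction in [10] and [2]. We include a proof because their hypotheses exclude some $F$, such as the loose triangle.

**Lemma 3.** *If there is no obstruction, then $(F,r)$ has the expected threshold.*

*Proof.* Suppose that $G^{(\ell)}(n,p)\to(F)_r$. Grow a minimal Ramsey subgraph from one edge, and stop at the first $X$ with $\rho(X)<0$. Then $\rho(X)\le-1/t$, and at most $D=t\ell+1$ steps were non-regular.

We count the isomorphism types of such $X$ with $M$ edges, numbering vertices and edges in order of creation. A non-regular step has at most $(\ell M+1)^{v(F)}$ descriptions. A run of consecutive regular steps can be performed in breadth-first order. It is then determined by the number of copies attached at each edge (at most $4^M$ choices) and by an ordered edge of $F$ for each copy (at most $(e(F)\ell!)^M$ choices). There are at most $D$ runs. So there are at most $K^M$ types, for some $K=K(F)$.

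For $p\le cn^{-\alpha}$, the expected number of copies of one type is at most $n^{v(X)}p^M\le c^Mn^{-1/t}$. With $c=1/(2K)$, the sum over all types and all $M$ is $O(n^{-1/t})$. ∎

It remains to rule out obstructions. For parts (a), (c) and (d) it suffices to do so when $r=2$.

## 3. A submodular inequality

We begin with a standard consequence of matroid partition.

**Lemma 4.** *Let $g:2^R\to\mathbb Z$ be submodular, with $|X|\le rg(X)$ for all nonempty $X$. Then $R$ has an $r$-colouring in which every nonempty monochromatic $X$ satisfies $|X|\le g(X)$.*

*Proof.* Replacing $g(X)$ by $\min_{Y\supseteq X}g(Y)$, we may assume that $g$ is increasing. By the Edmonds–Rota theorem [11, §11.1], the sets all of whose nonempty subsets satisfy $|X|\le g(X)$ are the independent sets of a matroid. By Edmonds' theorem [5], $R$ splits into $r$ independent sets provided that $|X|\le r\operatorname{rank}(X)$ for all $X$.

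Let $I$ be a basis of $X$. Call a nonempty $T\subseteq I$ *tight* if $g(T)=|T|$. By submodularity, the maximal tight sets $T_i$ are disjoint. Each $x\in X\setminus I$ lies in a circuit $C\subseteq I+x$. Here $|C|\ge2$ and $g(C)=g(C-x)=|C|-1$. So $C-x$ lies in some $T_i$, and $g(T_i+x)=g(T_i)$. Assign $x$ to this $T_i$.

The set consisting of $T_i$ and the elements assigned to it has $g$-value $|T_i|$, so it has at most $r|T_i|$ elements. Therefore $|X|\le r|I|$. ∎

**Lemma 5.** *Let $G$ be minimal with $G\to(F)_r$. Let $f:2^G\to\mathbb Z$ be submodular, and suppose that every copy $A$ of $F$ in $G$ satisfies*
$$f(A)\le|A|-1,\qquad f(A')\ge|A'|\quad\text{for }\emptyset\neq A'\subsetneq A.$$
*Then $e(G)>rf(G)$.*

*Proof.* Let $h(X)=rf(X)-|X|$. Choose disjoint nonempty sets $Y_1,\dots,Y_q\subseteq G$, with $q\ge0$, so that $\sum_i h(Y_i)$ is minimal and, subject to this, $q$ is minimal. Then each $h(Y_i)$ is negative. We are done if some $Y_i$ equals $G$, so suppose not.

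Put $R=G\setminus\bigcup_iY_i$ and $Y_I=\bigcup_{i\in I}Y_i$. For $X\subseteq R$ and $I\subseteq[q]$ define
$$g_I(X)=f(X\cup Y_I)-\sum_{i\in I}f(Y_i),\qquad g(X)=\min_I g_I(X).$$
The function $g$ is submodular, because
$$g_I(X)+g_{I'}(X')\ge g_{I\cup I'}(X\cup X')+g_{I\cap I'}(X\cap X').$$
Replacing the sets $Y_i$, $i\in I$, by the single set $X\cup Y_I$ cannot decrease $\sum h(Y_i)$. Hence
$$rg_I(X)\ge|X|\qquad\text{whenever }X\cup Y_I\ne\emptyset.\tag{2}$$
Colour $R$ using Lemma 4. By the minimality of $G$, colour each $Y_i$ with no monochromatic $F$.

Let $A$ be a copy of $F$ contained in no $Y_i$, and let $I=\{i:A\cap Y_i\ne\emptyset\}$. Adding the sets $Y_i$, $i\in I$, to $A$ one at a time and using submodularity gives
$$g_I(A\cap R)\le f(A)-\sum_{i\in I}f(A\cap Y_i)\le|A\cap R|-1.$$
By (2) the left side is nonnegative. So $A\cap R$ is nonempty and $g(A\cap R)<|A\cap R|$. Thus $A$ is not monochromatic, contradicting $G\to(F)_r$. ∎

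Write $a=\lfloor\alpha\rfloor$ and $s=(\alpha-a)t$. Thus $s$ is the remainder of $v(F)-\ell$ on division by $t$.

**Proposition 6.** *Let $G$ be an obstruction. For all integers $k\ge1$ and $j$ with $k\alpha-j<1$,*
$$e(G)-1\ \ge\ r\Big(k\big(v(G)-v(F)\big)-j\big(e(G)-e(F)\big)+t\Big).\tag{3}$$
*Moreover,*
$$s=0\qquad\text{or}\qquad(r-1)s\le\ell-a-1.\tag{4}$$

*Proof.* Put $\theta=k\alpha-j$ and
$$f(X)=k(v(X)-v(F))-j(e(X)-e(F))+t.$$
This function is integer-valued and submodular. It can be rewritten as
$$f(X)=k(\rho(X)-\rho(F))+\theta(e(X)-e(F))+t.$$
A copy $A$ of $F$ has $f(A)=|A|-1$. For $\emptyset\ne A'\subsetneq A$, (1) gives $f(A')\ge t-\theta|A\setminus A'|>|A'|-1$. So Lemma 5 yields (3).

Now let $s>0$. Take the largest $k$ with $k(\alpha-a)<1$, and take $j=ka$. Then $\theta=ks/t\ge1/2$. Put $E=e(G)-1$. We have $E\ge rt$, since otherwise $G$ splits into $r$ classes of at most $t$ edges. From $E\ge rf(G)$ and $\rho(G)\ge0$ we obtain
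$$rk(\ell-\alpha)\ \ge\ (r\theta-1)E+r(1-\theta)t\ \ge\ r(r-1)\theta t\ =\ rk(r-1)s.$$
Hence $(r-1)s\le\ell-\alpha<\ell-a$. ∎

## 4. General uniformity

Let $G$ be an obstruction and put $N=v(G)$.

### Proof of Theorem 1(c)

Let $r=2$ and $\mu=m_\ell(F)>1$. Then $a=0$ and $s=v(F)-\ell$, so (4) gives $v(F)<2\ell$.

If $\mu<4$, then $t=\mu s<4\ell\le2\ell\log_2(3\ell)$. If $\mu\ge4$, apply (3) with $j=0$ and $k=\lceil\mu\rceil-1\ge3\mu/4$. This gives $\mu N\ge e(G)>2k(N-\ell)$, so $N<3\ell$. Thus $G$ has at most $(3\ell)^{2\ell}$ copies of $F$. In a random 2-colouring each copy is monochromatic with probability $2^{-t}$. Hence again $t\le2\ell\log_2(3\ell)$. ∎

### Ownership

Suppose that $a\ge1$. Every $X\subseteq G$ satisfies $v(X)\ge a\,e(X)$. By Hall's theorem, we can let each edge *own* $a$ of its vertices, with no vertex owned twice. The other $\ell-a$ vertices of the edge form its *base*. Define a digraph on the edges of $G$ by letting $x\to y$ if $y$ owns a vertex in the base of $x$.

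### Proof of Theorem 1(b) for $\ell\ge4$

Suppose first that $s=0$, so $\alpha=a\ge1$. By (F2), every edge in a copy of $F$ has an in-neighbour in that copy. So every copy contains a directed cycle. Out-degrees are at most $\ell-1<r$. We can therefore colour the edges greedily, in any order, so that each differs from its earlier out-neighbours. Then no directed cycle is monochromatic, a contradiction.

If $s>0$, then (4) forces $a=0$ and $s=1$. So $v(F)=\ell+1$ and $\alpha=1/t$. By (3) with $k=t-1$ and $j=0$,
$$tN\ge e(G)>r\big((t-1)(N-\ell-1)+t\big).$$
For $N=\ell+1$ this contradicts $e(G)\le\ell+1$. For $N=\ell+2$ it fails because $\ell(2t-1)\ge t(\ell+2)$. It then fails for all larger $N$, because $r(t-1)\ge t$. ∎

The case $\ell=3$ of (b) is contained in (a).

### Proof of Theorem 1(d)

Let $r=2$. By (c) we may assume that $a\ge1$. Partition the digraph into directed paths $P_1,P_2,\dots$, choosing them successively so that $P_i$ cannot be extended beyond its last node $z_i$. Thus all out-neighbours of $z_i$ lie in $P_1\cup\dots\cup P_i$. Call the edges $z_i$ *terminal*. Let $\pi(i)<i$ be the largest $j$ with $z_i\to z_j$, or $0$ if there is none.

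Colour the terminal edges in order, giving $z_i$ the colour opposite to that of $z_{\pi(i)}$ whenever $\pi(i)>0$. Extend the colouring alternately along each path.

Let $A$ be a monochromatic copy of $F$. Call a vertex of $A$ *foreign* if no edge of $A$ owns it. By (4), the number of foreign vertices is
$$b=v(F)-a\,e(F)=\ell-a+s<2\ell.$$
Each non-terminal edge of $A$ contains a vertex owned by its successor, which has the opposite colour. These vertices are foreign and distinct, so $A$ has at most $b$ non-terminal edges. Let $W$ consist of the vertices these edges own, together with all foreign vertices. Then $|W|\le(a+1)b\le2\ell^2$.

Group the terminal edges $z_i\in A$ by the value of $\pi(i)$, and list the groups in increasing order of this value. If $\pi(i)>0$, then $z_{\pi(i)}$ owns a foreign vertex. So there are at most $b+1\le2\ell$ groups.

A base vertex of $z_i\in A$ outside $W$ is owned by some $z_{i'}\in A$ with $\pi(i')<i'\le\pi(i)$, that is, by an edge of an earlier group. By (F1), distinct edges of $A$ have distinct bases. Suppose that $W$ and the earlier groups cover at most $M$ vertices, where $M\ge2\ell^2$. Then the next group raises this number to at most $M+aM^{\ell-a}\le M^\ell$. Hence $v(F)\le(2\ell^2)^{\ell^{2\ell}}$. ∎

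## 5. Three-uniform hypergraphs

We now prove Theorem 1(a). Let $\ell=3$ and $r=2$, and suppose that $G$ is an obstruction. Since $\alpha<2$, condition (4) leaves three possibilities:
$$\alpha=1;\qquad \alpha=1+1/t;\qquad \alpha<1\text{ and }v(F)\le5.$$
In the first two, $F$ is linear by (F1).

Fix a minimal family $\mathcal H$ of copies of $F$ such that every 2-colouring of $G$ makes some member monochromatic. By the minimality of $G$, the members of $\mathcal H$ cover $G$, and $G$ can be grown from any nonempty subgraph using members of $\mathcal H$.

**Petal property.** *For every $A\in\mathcal H$ and every edge $y\in A$, some $A'\in\mathcal H$ shares exactly the edge $y$ with $A$.*

To see this, colour $G$ so that $A$ is the only monochromatic member, and switch the colour of $y$. Any member that is now monochromatic will do. We call $A'$ a *petal* of $A$ at $y$. In particular, if $F$ has minimum degree at least 2, then $G$ has minimum degree at least 3.

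### 5.1. The case $\alpha=1$

By (F2), $F$ has minimum degree at least 2. Since $e(G)\le v(G)$, it follows that $G$ is 3-regular. The petal property now forces $F$ to be 2-regular. As $v(F)=e(F)+2$, it has four edges. Any two of them meet, and any three determine the fourth.

Each edge $y$ lies in some $A,A'\in\mathcal H$ sharing only $y$, and these contain all the edges meeting $y$. Any copy through $y$ therefore shares three edges with $A$ or $A'$, and so equals it. Thus each edge lies in exactly two copies. By Hall's theorem we can assign to each copy two of its edges, with no edge assigned twice. Colouring each such pair with both colours gives a contradiction.

### 5.2. The case $\alpha=1+1/t$: exposed edges

We name three linear 3-graphs.

- A *bow-tie* consists of two edges sharing one vertex, its *centre*.
- A *triangle* consists of three edges meeting pairwise in three different vertices, its *corners*.
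- A *sail* has a *boom* $\{u_1,u_2,u_3\}$ and three *spokes* $\{h,u_i,w_i\}$, on seven distinct vertices. Its *apex* is $h$.

Put $\kappa(X)=v(X)-e(X)$ and $\beta(X)=t\rho(X)=t\kappa(X)-e(X)$. Then $\kappa(F)=3$ and $\beta(F)=2t-1$. By (1), every subgraph of $F$ with at least two edges has $\kappa\ge3$. If $t=2$, then $F$ is the triangle.

In Sections 5.2–5.5 we measure costs using $\beta$. A step with overlap $J$ then costs
$$t(\kappa(J)-3)+(\text{number of new edges}).$$
In particular, a step of cost 1 adds one edge and has $\kappa(J)=3$.

Let $A\in\mathcal H$ and $A\subseteq Z\subseteq G$. An edge $y\in A$ is *exposed* in $Z$ if two of its vertices lie in no edge of $Z\setminus A$. These two vertices have degree one in the overlap $J$ of $Z$ with a petal at $y$. By (F2), the petal is not contained in $Z$.

If $J$ has another edge, then deleting $y$ and these two vertices lowers $\kappa(J)$ by one. So in that case $\kappa(J)\ge4$ unless $J$ is a bow-tie. Adding the petal is therefore a step of one of four types:

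| Type | Overlap | Cost |
|---|---|---|
| regular | $y$ | $0$ |
| B | a bow-tie containing $y$ | $t-1$ |
| V | $y$ and one isolated vertex | $t$ |
| X | $\kappa(J)\ge4$ | at least $t+1$ |

After a regular step, every new edge is exposed. Since $G$ is finite, repeatedly adding petals at exposed edges must lead to a non-regular step. Since $\beta\ge0$ on subgraphs of $G$,
$$\text{if $Z$ has an exposed edge, then }\beta(Z)\ge t-1.\tag{5}$$

### 5.3. The case $\alpha=1+1/t$, where $F$ is neither the triangle nor the sail

Here $t\ge3$. We use three observations.

**(i)** *A V-step leaves an exposed edge.* Otherwise every new edge contains the isolated vertex of $J$ and a vertex of $y$. By linearity, $F$ would be the triangle or the sail.

**(ii)** *If a B-step leaves no exposed edge, then $F$ consists of a bow-tie $\{c,p,p'\},\{c,q,q'\}$ and $t-1$ cross edges. Each cross edge consists of one of $p,p'$, one of $q,q'$, and a vertex of degree one.* Indeed, every new edge has two old vertices, $F$ is linear, and there are $t-1$ new vertices. As $F$ is not the sail, we may then assume that there are cross edges on both $pq$ and $p'q'$.

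**(iii)** *For each edge $x$ of $F$, there are two other edges $y,y'$ with $|y'\cap(x\cup y)|\le1$.* Otherwise any two other edges meet $x$ in different vertices and meet each other outside $x$. Then $t=3$, and $v(F)=7$ forces $F$ to be the sail.

Suppose that a copy $A$ has just been added by a regular step along $x$. To *proceed carefully* means to choose $y,y'\in A$ as in (iii), add a petal at $y$, and repeat with the new copy until the first non-regular step. If the last petal avoids $V(A)\setminus(x\cup y)$, where $A$ is the preceding copy, then $y'$ is still exposed.

**The first non-regular step.** We construct a subgraph $Z_1$ that has an exposed edge and is obtained from one edge by regular steps followed by one non-regular step.

Suppose that two members of $\mathcal H$ share exactly one edge and some further vertex. They cannot share two further vertices, as that would cost at least $2t$. Let $Z_1$ be their union, and apply (i). If there are no such members, start with any member and any edge $x$ of it, and proceed carefully. Each petal then meets the preceding copy only in the vertices of $y$, so an exposed edge remains.

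By (5), $\beta(Z_1)\ge t-1$. So the non-regular step has type B or V, and $\beta(Z_1)$ is $t$ or $t-1$ respectively.

**The second non-regular step.** Continue from $Z_1$ by adding petals at exposed edges, in any way, up to the next non-regular step. The result $Z_2$ has $\beta(Z_2)\le1<t-1$, so it has no exposed edge. The last step costs at most $t$, so by (i) it has type B. Hence $F$ has the form in (ii).

This continuation cannot begin with a regular step. If it did, we could then proceed carefully. The overlap of the final B-step would consist of $y$ and an edge outside $A$, so $y'$ would remain exposed. Therefore *every petal at an exposed edge of $Z_1$ gives a B-step*.

By (5), no regular step can follow $Z_2$. So $G$ is obtained from $Z_2$ by at most one further step, of cost 1. If $\beta(Z_1)=t-1$, then $G=Z_2$.

**Every nonempty subgraph of $G$ has a vertex of degree one.** Suppose that $H\subseteq G$ has minimum degree at least 2. Consider the last step that adds an edge of $H$. Its overlap $J$ has $\kappa(J)\le3$. Let $S$ be the set of edges of $H$ added in this step, and let $U$ be the set of new vertices they cover. Then
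$$3\le\kappa(J\cup S)=\kappa(J)+|U|-|S|,$$
so $|U|\ge|S|$. Each vertex of $U$ lies in at least two edges of $S$, so the incidence graph between $U$ and $S$ contains a cycle. By linearity, this cycle uses at least three elements from each side.

Now $F$ has only five vertices of degree at least 2. Each edge contains at least two of them, and any two edges together contain at least three. It follows that $|U|=|S|=3$, that $J$ has one edge, and that $\kappa(J)=3$. So this step is a V-step producing $Z_1$. Each edge of $S$ contains exactly two vertices of $U$, and is therefore exposed in $Z_1$.

Take distinct $y,y'\in S$ and $u\in U\cap(y'\setminus y)$. A petal at $y$ gives a B-step that completes $G$, and this petal avoids $u$. A petal at $y'$ gives a B-step in which $u$ is a non-central vertex of the bow-tie. By (ii), it contains an edge through $u$ outside $Z_1$. This is a contradiction.

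**The colouring.** We can therefore order $V(G)$ so that each vertex is the last vertex of at most one edge. Colour the edges in order of their last vertices. Give each edge the colour opposite to that of the edge ending at its middle vertex, if there is one. Then the last vertex of any edge is the first vertex of every other edge of the same colour that contains it.

Consider a monochromatic copy of $F$, labelled as in (ii). Suppose that $c$ is last in $cpp'$. Then it is first in $cqq'$, so the last vertex of $cqq'$ comes after $p$ and $p'$. That vertex is then not first in its cross edge, which is impossible. By symmetry, $c$ is last in neither edge.

Say $p$ is last in $cpp'$. Then $p'<p<q$. Since $q$ is not first in the cross edge on $pq$, the last vertex of $cqq'$ is $q'$. This gives $q<q'<p'$, a contradiction.

### 5.4. The sail

Here and in Section 5.5, a *leaf* is a vertex of degree one in $G$. By (F2), each edge has at most one leaf. Call an edge *thin* if it has a leaf, and *thick* otherwise. The two non-leaves of a thin edge are its *ends*.

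No two thin edges have the same ends. Otherwise we could delete one, colour the rest, and give the deleted edge the colour of the other. Since $F$ is linear, this creates no monochromatic copy.

Let $F$ be the sail, so that $\beta=3v-4e$.

**Claim.** *Every non-leaf lies in at least two thick edges.*

*Proof.* Suppose that a non-leaf $h$ lies in at most one thick edge, called $x$ if it exists. Write $g_u$ for the thin edge with ends $h,u$. Delete all thin edges at $h$ and colour the rest with no monochromatic sail, and with $x$ red.

A sail containing $g_u$ either has apex $h$, or has apex $u$ and boom $x$. So extending the colouring amounts to satisfying clauses of three kinds:

1. For a boom $\{u,u',u''\}$, the edges $g_u,g_{u'},g_{u''}$ do not all have the boom's colour.
2. For a red boom with spokes $g_u,g_{u'},x$, the edges $g_u,g_{u'}$ are not both red.
3. For an apex $u\notin x$ with red spokes to the two vertices of $x\setminus\{h\}$, the edge $g_u$ is blue.

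Take a minimal unsatisfiable set of clauses, and let $U$ index its variables. Suppose it has $i$ clauses of kind 3, whose vertices $u$ we call *forced*, and $j$ other clauses. Clearly $j\ge1$. A minimal unsatisfiable set has more clauses than variables (Tarsi's lemma [1]), so $i+j\ge|U|+1$. By minimality, the $j$ booms are distinct and the red ones contain no forced vertex. So none of them is a red spoke from a clause of kind 3.

Let $Y$ consist of $x$, the edges $g_u$ with $u\in U$, the $j$ booms, and those red spokes. Put $W=U\cup\{h\}\cup x$. The red spokes cover $2i$ pairs consisting of a forced vertex and a vertex of $x\setminus\{h\}$. A spoke with a vertex outside $W$ covers one such pair and contributes at most $-1$ to $\beta(Y)$. A spoke inside $W$ covers at most two and contributes $-4$. Hence
$$0\le\beta(Y)\le5+2|U|-2i-4j\le3-2j.$$
Thus $j=1$ and $i=|U|$. All variables are forced, so the boom is blue and equals $U$.

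A spoke inside $W$, or two spokes sharing a vertex outside $W$, would lower the bound by at least 2. So $\beta(Y)=1$, and $Y$ consists of $x$, the boom, and nine edges that each have a vertex of degree one in $Y$. By (5), no regular step can follow, so $G$ has at most one more edge. Colour the nine edges blue and the remaining edges, at most three, red. There is no monochromatic sail, a contradiction. ∎

Any two edges of a sail meet. By the petal property, the degrees of the three vertices of any edge of $G$ therefore sum to at least 9.

Let each thin edge send charge $1$ to its leaf and $1/6$ to each end. Let each thick edge send $1/2$, $5/12$ or $1/3$ to each of its vertices, according as that vertex has degree $2$, $3$ or at least $4$. Each edge sends at most $4/3$. By the Claim, each vertex receives at least $1$, and a vertex of degree at least 5 receives more.

Thick edges exist. A thick edge sends exactly $4/3$ only if two of its vertices have degree 2, and then the third has degree at least 5. So $v(G)<4e(G)/3$, a contradiction.

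### 5.5. The triangle

Now $\beta=2v-3e$. Form a multigraph $S$ on the non-leaves by replacing each thin edge with its pair of ends, and each thick edge with its three pairs. Colourings of $G$ induce colourings of $S$. The corners of a triangle in $G$ span a triangle in $S$ whose sides come from three different edges of $G$.

Every vertex set $W$ spans at most $2|W|$ edges of $S$. This follows by applying $\beta\ge0$ to the edges of $G$ with at least two vertices in $W$.

**The multigraph $S$ is 4-regular.** By the petal property, the ends of a thin edge have degree at least 3 in $G$. So a vertex $w$ of degree at most 3 in $S$ lies in exactly three edges of $G$, all thin. Let their other ends be $u_1,u_2,u_3$. As four vertices span at most eight edges of $S$, some pair, say $u_1u_2$, has multiplicity at most one.

Colour the other edges of $G$ with no monochromatic triangle, and so that $u_1u_2$ is not red. Colouring $wu_1,wu_2$ red and $wu_3$ blue gives a contradiction. Thus $S$ has minimum degree at least 4, and so is 4-regular.

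If there are no thick edges, then $S$ has a proper 5-vertex-colouring. Pulling back the colouring of $K_5$ by two 5-cycles gives a contradiction.

So let $T=\{w_1,w_2,w_3\}$ be thick. By the petal property, one of its vertices, say $w_1$, has degree at least 3 in $G$. The other edges at $w_1$ are then two thin edges $g,g'$, with other ends $u,u'$. Every triangle through one of $g,g'$ contains $T$ or the other.

Consider any colouring of $G-\{g,g'\}$ with no monochromatic triangle, say with $T$ red. The extensions that colour $(g,g')$ as (red, blue), (blue, red) and (blue, blue) all fail. Therefore:

$(\ast)$ We have $u,u'\notin T$. In $S$, each of $u,u'$ has a red edge to $\{w_2,w_3\}$, and there is a blue edge $uu'$.

Suppose that recolouring $T$ blue created no monochromatic triangle in $G-\{g,g'\}$. Then $(\ast)$ would also hold with the colours exchanged, and $u$ would have degree at least 5 in $S$. So $S$ has blue edges $w_2z$ and $w_3z$ for some $z\notin T$.

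Each of $w_2,w_3$ has just two edges of $S$ not coming from $T$. After relabelling, the red edges in $(\ast)$ are therefore $w_2u$ and $w_3u'$. All four of these edges come from thin edges, since a thick edge contributes two edges of the same colour at each of its vertices. In particular, $z\ne u,u'$.

Applying $(\ast)$ at $w_2$ and at $w_3$ shows that $uz,u'z\in S$. As $G$ is connected, $S$ is an octahedron, and the hexagon $w_1uw_2zw_3u'$ comes from thin edges.

Colour this hexagon alternately. If the sides of $uu'z$ come from three different edges, use both colours on them. Every triangle of $S$ other than $uu'z$ and $T$ contains two consecutive edges of the hexagon. So $G$ has no monochromatic triangle, a contradiction.

### 5.6. The case $\alpha<1$ and $v(F)\le5$

Put $N=v(G)$. We use the following colouring of $K_6^{(3)}$ on $\mathbb Z_5\cup\{\infty\}$. The triples $\{\infty,i,i+1\}$ and $\{i,i+1,i+3\}$ are red, and all others are blue. Each pair lies in two edges of each colour. So each vertex link is a 5-cycle in each colour, and each 5-set spans five edges of each colour. Call this the *standard colouring*.

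**Three edges on four vertices.** Here $e(G)\le2N$. Let $\partial G$ be the graph of pairs covered by edges of $G$. Define a 3-graph $G^*$ whose vertices are these pairs, by replacing each edge of $G$ with the set of its three pairs.

Copies of $F$ become triangles, so $G^*$ is Ramsey for the triangle. By Section 5.5, it has a subgraph with $2v-3e<0$. We can grow $G^*$ from this subgraph using the triangles that come from copies of $F$, and these steps do not increase $2v-3e$. Hence
$$e(\partial G)<\tfrac32e(G)\le3N.\tag{6}$$

The standard colouring has no monochromatic $F$, and $F$ covers all pairs of its vertices. So $\partial G$ is not 6-colourable. Therefore some vertex set $Y$ induces a subgraph of $\partial G$ of minimum degree at least 6, which has at least $3|Y|$ edges.

Grow $G$ from an edge with as many vertices in $Y$ as possible. Each later vertex is adjacent in $\partial G$ to all three vertices of an earlier edge. If the first edge lies in $Y$, this gives $3(N-|Y|)$ pairs not contained in $Y$.

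Otherwise $Y$ contains no edge of $G$, and the first edge has two vertices in $Y$. Its third vertex supplies only two pairs, but any later vertex of $Y$ supplies an extra pair to an earlier vertex outside $Y$. In both cases $e(\partial G)\ge3N$, contradicting (6).

It remains to treat $K_4^{(3)}$ and the case $v(F)=5$, $3\le t\le9$. In the latter case $m_3(F)=t/2$, and strict balancedness implies that $F$ has minimum degree greater than $t/2$.

By the minimality of $G$, every 2-colouring of a vertex link of $G$ contains a monochromatic copy of a vertex link of $F$. Also, some link of $G$ has at most $3m_3(F)$ edges.

**$F=K_4^{(3)}$, or $v(F)=5$ and $t=6$.** Every link of $F$ contains a cycle of length at most 4, and some link of $G$ has at most nine edges. By Nash-Williams' arboricity theorem, that link is a union of two forests or is a subgraph of $K_5$, which is a union of two 5-cycles. Either way we have a contradiction.

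**$v(F)=5$ and $t=4$.** The complements of the five edges of $F$ form a graph of maximum degree at most 2 on five vertices, hence a 5-cycle. So every link of $F$ is a path with three edges. It suffices to colour any graph with at most six edges with no such path monochromatic.

If the maximum degree is at most 2, colour alternately along each component. Otherwise colour the star at a vertex $z$ of maximum degree red, and the rest blue. This works unless $z$ has degree 3 and the rest is a path $u_1u_2u_3u_4$. If some edge of that path contains no neighbour of $z$, recolour it red.

Otherwise, by symmetry, $z$ is adjacent to $u_2$, and also to $u_3$ or $u_4$. If $z$ is adjacent to $u_3$, let the red edges be exactly the triangle $zu_2u_3$. If not, let them be exactly $u_1u_2$, $u_2z$ and $u_3u_4$. In each case neither colour contains a path with three edges.

**$v(F)=5$ and $t\in\{3,5,7,8,9\}$.** By (3) with $j=0$ and $k=\lceil t/2\rceil-1$,
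$$2k(N-5)+2t+1\le e(G)\le tN/2.\tag{7}$$
For each of these values of $t$ this gives $N\le6$. If $t\ge5$, the standard colouring gives a contradiction.

Let $t=3$. The complements of the four edges of $F$ form a graph of maximum degree at most 2 on five vertices. This graph is a 4-cycle, a triangle with a disjoint edge, or a spanning path. In the first case $F$ has a 4-cycle as a link. In the second, some pair lies in three edges of $F$. The standard colouring avoids both.

In the third case no vertex lies in all edges of $F$. So every vertex of $G$ misses at least four edges, as otherwise we could colour its star red and the rest blue. By (7), $(N,e(G))$ is $(5,7)$ or $(6,9)$. The first is impossible, since all degrees would be at most 3. In the second, all degrees lie between 3 and 5, so the degree sequence is $(5,5,5,4,4,4)$ or $(5,5,5,5,4,3)$.

A vertex of degree 5, 4 or 3 is missed by at most 1, 5 or 9 copies of $F$ respectively. For the last bound, take the complements of the six remaining edges within the remaining five vertices. This graph has a vertex of degree 4 or two vertices of degree 3, so at least six of its 15 four-edge subgraphs are not paths.

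Thus $G$ contains at most 18 copies of $F$. Each is monochromatic in exactly six of the $\binom94=126$ colourings with four red edges. Since $18\cdot6<126$, some colouring has no monochromatic copy.

This excludes every obstruction for $\ell=3$. With Lemma 3, the proof of Theorem 1 is complete. ∎
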